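# The Kuramoto model is dynamically universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every diffeomorphism of every closed manifold can be approximated, in any $C^r$ topology, by the first-return map of the classical all-to-all Kuramoto model on an attracting invariant manifold. Only the number of oscillators and their natural frequencies are chosen. The dynamics takes place between stably synchronized clusters and persists for an open set of frequencies. Conversely, every closed invariant manifold without phase-locked states has a global cross-section, so the restriction to return maps is necessary. It follows that the model has uniformly hyperbolic strange attractors, can have infinitely many coexisting stable periodic orbits, and has solutions without mean frequencies. Universality also holds in the continuum limit.

## 1. Introduction

The Kuramoto model [13] is

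$$\dot\theta_i=\omega_i+\frac KN\sum_{j=1}^N\sin(\theta_j-\theta_i),\qquad \theta_i\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1}$$

We fix $K>0$ and consider the flow modulo the common rotation of all phases. Its equilibria are the phase-locked states. We ask what the model can do when it does not lock.

### Previous results

Rigorous results on (1) concern regular behaviour.

- The stable phase-locked state is unique [1, 15], and generic solutions lock at strong coupling [9].
- The phase portrait for identical frequencies is described in [4].
- There are criteria for partial locking [3] and for the stability of certain invariant tori [7]. The onset of synchrony in the continuum limit is analysed in [6].
- Menara, Baggio, Bassett and Pasqualetti [14] gave conditions under which the cluster synchronization manifold, where phases agree within each cluster, is exponentially stable. See also Kato and Ishii [11]. The finite-frequency criterion of [14] is limited to two clusters, whose relative motion can be solved explicitly.

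Chaos has been observed numerically in (1) [20, 5], between synchronized clusters [22], and in two-population models with phase lags [2]. To my knowledge, the existence of a chaotic attractor in (1) had not been proved.

We determine, up to approximation and a change of time, all possible motions of stably synchronized clusters on closed invariant manifolds without locked states.

### Results

A compact invariant submanifold $V$ of a local diffeomorphism $P$ is *$r$-normally attracting* if, for some $k\ge1$,

$$\|DP^k|_{\text{normal bundle}}\|\cdot\max\{1,\|(DP^k|_{TV})^{-1}\|\}^r<1 .$$

We use the standard **persistence theorem** ([8], [10, Theorem 4.1]). Such a manifold attracts all nearby orbits exponentially, and every map $C^r$-close to $P$ has an $r$-normally attracting invariant manifold $C^r$-close to $V$.

A flow **carries** a diffeomorphism $\tilde F$ of a closed manifold $M$ if there are a transverse hypersurface $\Sigma$ and a $C^r$ embedding $\jmath:M\to\Sigma$ such that:

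- the first-return map $P$ to $\Sigma$ is defined near $\jmath(M)$ and satisfies $P\circ\jmath=\jmath\circ\tilde F$;
- $\jmath(M)$ is $r$-normally attracting for $P$.

The orbits through $\jmath(M)$ then form an attracting invariant manifold of the flow.

**Theorem 1 (universality).** *Let $F$ be a smooth diffeomorphism of a closed manifold $M$, let $r\ge1$, and let $\mathcal U$ be a $C^r$ neighbourhood of $F$. For every sufficiently large $N$ there is a nonempty open set of $\omega\in\mathbb R^N$ for which (1) carries some $\tilde F\in\mathcal U$. Moreover:*

1. *This set contains a vector $\omega$ whose distinct entries $\Omega_a$ do not depend on $N$ and occur in proportions converging to positive limits $\pi_a$. For this $\omega$, the cluster synchronization manifold is locally exponentially stable and contains $\jmath(M)$. The return times lie between positive constants independent of $N$.*
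2. *Let $(F_\tau)$ be a smooth family parametrized by a torus $\mathcal T$. For large $N$ there is a smooth family $\omega(\tau)$ for which (1) carries $\tilde F_\tau$, with $(z,\tau)\mapsto\tilde F_\tau(z)$ in any prescribed $C^r$ neighbourhood of $(z,\tau)\mapsto F_\tau(z)$.*

**Proposition 2 (converse).** *Every closed invariant $C^1$ submanifold of (1) that contains no phase-locked state has a global cross-section. The flow on it is therefore a time-changed suspension of a diffeomorphism.*

**Corollary 3.** *Statements (a)–(c) hold for all sufficiently large $N$.*

*(a) Any given structurally stable diffeomorphism is carried by (1), up to topological conjugacy, for an open set of $\omega$. In particular, (1) has uniformly hyperbolic strange attractors whose largest Lyapunov exponent is bounded below by a positive constant independent of $N$.*

*(b) For some $\omega$, the flow has infinitely many asymptotically stable periodic orbits.*

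*(c) For an open set of $\omega$, there is a solution for which some mean frequency $\lim_{t\to\infty}\theta_i(t)/t$ does not exist.*

*(d) For $F$ and $\mathcal U$ as in Theorem 1, there is a finite mixture of Lorentzian frequency densities whose Ott–Antonsen equations [18] carry some $\tilde F\in\mathcal U$ inside the open unit polydisc.*

These are existence results. The values of $N$ produced are very large and the open sets are very small. Nothing is claimed about typical frequencies.

### Method

At weak coupling, three clusters with frequencies in arithmetic progression interact at second order. Such resonant triplet terms are known from normal form theory; see [17]. The key observation here is that in (1) the interaction pushes the two outer clusters and exerts no force on the middle one. The middle cluster therefore acts like the gate of a transistor. We build a circuit by choosing which three-term progressions the frequency set contains.

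Averaging leaves a fast phase, so the natural return map is close to the identity. We lock this phase to a slow clock by frequency dividers with $O(L)$ clusters and period of order $3^L$. All losses in the estimates are polynomial in $L$, so the exponential gain absorbs them.

Realizing prescribed dynamics on an invariant manifold is a strategy used by Poláčik [19] for parabolic equations. Long iterates of near-identity maps are central to Turaev's work on universal maps [23].

## 2. A model theorem

Let $\tau$ range over a torus $\mathcal T$, possibly a point. Call a vector field $X$ on $\mathbb T^n$, depending on $\sigma\in\mathbb T$ and on $\tau$, *admissible* if

$$X_j(x,\tau,\sigma)=\sum_{\kappa:\,j(\kappa)=j}A_\kappa\cos\big(x_j+4k_\kappa\cdot x+l_\kappa\sigma+\alpha_\kappa(\tau)\big). \tag{2}$$

Here $\kappa$ runs over a finite set, $A_\kappa>0$, $k_\kappa\in\mathbb Z^n$, $l_\kappa\in\mathbb Z$, and $\alpha_\kappa:\mathcal T\to[\pi/4,7\pi/4]$ is smooth.

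**Theorem 4.** *There is an absolute integer $D\ge1$ with the following property. Let $X$ be admissible, and let $G_\tau$ be the solution map of $dx/d\sigma=X$ from $\sigma=0$ to $\sigma=2\pi D$. Then Theorem 1 holds for the family $G_\tau$ on $\mathbb T^n$. The normal contraction per return can be made arbitrarily strong.*

Sections 3–6 prove this. Throughout them $X$ and $r$ are fixed, $L$ is a large integer, and $\eta=L^{-4}$. "Bounded" means bounded independently of $L$. We write $O^*(\xi)$ for a quantity of size at most $CL^C\xi$. For functions, this bound also applies to derivatives of each fixed order. Vectors carry the supremum norm.

## 3. The frequency set

A *junction* is a triple $(a,b,c)$ of distinct real numbers, identified with $(c,b,a)$. Its *middle* is $b$ and its *ends* are $a$ and $c$. A finite set with a list of junctions is **clean** if

- distinct points differ by at least $\eta$, and
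- $|a-2b+c|\ge\eta/2$ for every triple of distinct points that is not a listed junction.

Given the first condition, the second needs checking only for $a<b<c$.

### 3.1 Dividers

Let $\mathcal I=\{0,4,14,30,64,134,270\}$. Each element exceeds twice the previous one, so $\mathcal I$ contains no three-term progression.

Choose digits $g_1=4$, $g_i\in\{4,14,30\}$ for odd $i$, and $g_i\in\{64,134,270\}$ for even $i$. Each of the two digit sets is a complete residue system modulo 3. Put

$$y_0=0,\qquad y_i=\frac{2y_{i-1}+g_i}{3},\qquad p_i=2y_i-g_i\qquad(1\le i\le L).$$

The *divider* is the set $\mathcal I\cup\{y_i,p_i:1\le i\le L\}\subset[-270,540]$, with junctions

$$(g_i,y_i,p_i),\qquad (p_i,y_{i-1},y_i). \tag{3}$$

Both are exact progressions. Both $y_i$ and $p_i$ have exact denominator $3^i$, and $y_i\neq p_i$.

**Lemma 5.** *There is an integer $d\ge1$ such that, for infinitely many $L$, there are two clean dividers with $y_L'-y_L=d\,3^{-L}$.*

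*Proof.* We first show that (3) lists all exact progressions. Let $3^i$, with $i\ge1$, be the largest denominator in a progression. The coefficients $1,-2,1$ are prime to 3, so this denominator occurs at least twice. The progression therefore contains $y_i$ and $p_i$. Its third point is one of

$$2y_i-p_i=g_i,\qquad (y_i+p_i)/2=y_{i-1},\qquad 2p_i-y_i=2y_{i-1}-g_i .$$

The last number is not in the divider. For $i=1$ it is $-4$. For $i\geq2$ it has denominator $3^{i-1}$, differs from $p_{i-1}$ because $g_i\ne g_{i-1}$, and differs from $y_{i-1}$ because $y_{i-1}\notin\mathbb Z$.

Now choose $g_2,\dots,g_L$ independently and uniformly. The residue of

$$3^Ly_L=\sum_{i=1}^L2^{L-i}3^{i-1}g_i$$

modulo $3^L$ determines the digits successively. It is therefore uniform on the $3^{L-1}$ residues in one nonzero class modulo 3.

In the group $3^{-L}\mathbb Z/\mathbb Z$, multiplication by 2 is invertible, $2y_{i-1}=3y_i$, and $p_i=2y_i$. Hence each form $a-b$ or $a-2b+c$ in the named points equals $my_L$ modulo 1, for an integer $m$ independent of the digits.

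Either $my_L$ is always an integer, or for some $l\ge1$ it is uniform on $3^{l-1}$ elements of $3^{-l}\mathbb Z/\mathbb Z$. At most $2\eta3^l$ nonzero elements of this group lie within $\eta$ of 0. So each form has absolute value in $(0,\eta)$ with probability at most $6\eta$. There are $O(L^3)$ forms. For large $L$, at least half of the digit sequences therefore give clean dividers.

These sequences give at least $3^{L-1}/2$ distinct integers $3^Ly_L$ in $[0,270\cdot3^L]$. Two of them differ by at most 2000. Some value $d$ of this difference occurs for infinitely many $L$. ∎

Fix this $d$, put $D=4d$, and let $L\to\infty$ along the values in Lemma 5.

### 3.2 Enlarging a clean set

**Lemma 6.** *Let $S$ be clean and of diameter at least 1. Each of the following operations preserves cleanness.*

**Far placement.** *Let $T$ be clean, let $S,T\subset[-R,R]$ with $R\ge1$, and let $|t|\ge5R$. Add $t+T$ with its junctions.*

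**Doubling.** *Add $z=2\max S-\min S$ and the junction $(\min S,\max S,z)$.*

**Linking.** *Let $a,b,b',c\in S$ satisfy $c=a+2(b-b')$ with $b\ne b'$. Double four times, and let $E$ be the new maximum. Add*

$$q=2E-a,\qquad q'=2b-q,\qquad q''=2b'-q'=2E-c$$

*and the junctions*

$$(a,E,q),\quad(q,b,q'),\quad(q',b',q''),\quad(q'',E,c). \tag{4}$$

*Proof.* In far placement, a form involving both sets contains $t$ with a nonzero integer coefficient. The rest of the form is at most $4R$ in absolute value.

In doubling, for $u,v\in S$,
$$u-2v+z=(u-\min S)+2(\max S-v).$$
Each summand is zero or at least $\eta$.

For linking, translate so that the original set has minimum 0 and maximum $R\ge1$. Doubling adds $2R,4R,8R$ and $E=16R$. We have $q,q''\in[31R,32R]$, $q'\in[-32R,-29R]$, and $|q-q''|=|a-c|\ge\eta$. The table lists all triples $u<v<z$ containing one of these three points.

| Case | $u-2v+z$ |
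|---|---|
| $u=q'$, $z\le E$ | at most $-13R$ |
| $u=q'$, $z=q$ or $q''$ | $2(b-v)$ or $2(b'-v)$ |
| $u\ge0$, $v\le8R$, $z=q$ or $q''$ | at least $15R$ |
| $u\ge0$, $v=E$, $z=q$ or $q''$ | $u-a$ or $u-c$ |
| $u\ge0$, $\{v,z\}=\{q,q''\}$ | at most $-14R$ |

The only values smaller than $\eta$ in absolute value come from (4). ∎

### 3.3 The circuit

We call the points of $S$ *nodes*. Each node $c$ will have a vector $\ell_c\in\mathbb Z^n$, and we write $\hat c=(c,\ell_c)$. Its intended phase is $c\varphi+\ell_c\cdot x$ plus a constant, where $\varphi$ is the fast phase. Let $\mathbf e_j$ denote the standard basis vectors.

**Proposition 7.** *There are a bounded clean set $S\subset3^{-L}\mathbb Z$ with $|S|=O(L)$ and bounded vectors $\ell_c$ with the following properties. The junctions of $S$ are exactly those in (C1) and (C2).*

**(C1)** *The* sources *are the nodes $0$ and $1$, with $\ell=0$, and integers $s_1,\dots,s_n$, with $\ell_{s_j}=\mathbf e_j$. Every other node $c$ is* locked*: it has a junction $(\operatorname{par}c,\operatorname{gate}c,c)$ with*
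$$\widehat{\operatorname{par}c}-2\,\widehat{\operatorname{gate}c}+\hat c=0 .$$
*Iterating the parent map $\operatorname{par}$ leads from $c$ to $0$ in a bounded number of steps, called the* depth *of $c$.*

**(C2)** *For each $\kappa$ there are locked nodes $a_\kappa$ (an* anchor*) and $w_\kappa$ (a* valve*), all distinct. They form an* output junction *$(s_{j(\kappa)},w_\kappa,a_\kappa)$ with $w_\kappa<s_{j(\kappa)}$ and*
$$\hat s_{j(\kappa)}-2\hat w_\kappa+\hat a_\kappa=\big(l_\kappa D3^{-L},\ \mathbf e_{j(\kappa)}+4k_\kappa\big).$$
*A valve is neither the parent nor the gate of any locked node. Its parent is larger than it, has no other child, and is neither a gate nor an anchor.*

**(C3)** *The locked nodes form a bounded number of linearly ordered blocks. Two blocks are translates of the sets $\{y_i,p_i\}_{1\le i\le L}$ of two dividers, with junctions (3) read as (parent, gate, child). The other blocks are single nodes. Apart from the relations (3) inside a divider block, the parent and gate of a node are sources or lie in earlier blocks. Divider nodes have $\ell=0$.*

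*Proof.* Let $o=11\cdot2^{h-4}$, where $h$ is chosen in Step 3. Steps 1 and 2 build a *core* around $o$. Positions in the core relative to $o$ do not depend on $h$. Every large constant below is independent of $L$.

**Step 1: the main nodes.** Take the dividers of Lemma 5. Translate the first by $o$ and the second by $o+Q$, with $Q$ large and even. From now on $y_L,y_L'$ denote the translated nodes. Add the sources $s_j$ successively at large even distances from $o$. These are far placements.

For each $\kappa$ in turn, put $s=s_{j(\kappa)}$, choose a large even $t$, and add

$$\hat a_\kappa=(s-2t,\,0),\qquad \hat w_\kappa=(s-t-2l_\kappa d3^{-L},\,-2k_\kappa).$$

These satisfy the identity in (C2). A form involving a new node has a nonzero coefficient of $t$, except for
$$u-2w_\kappa+a_\kappa=u-s+O(3^{-L})$$
with $u$ an old node. This has absolute value at least $\eta/2$ unless $u=s$. The set remains clean.

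**Step 2: instructions.** An *instruction* $c:=a+2(b-b')$, with $b\ne b'$, is an identity $\hat c=\hat a+2(\hat b-\hat b')$ between nodes. We may use the *ladder* $\{0,1,2,4,\dots,2^h\}$, with $\ell=0$, which is added in Step 3. The node $o$ has the instruction
$$o:=2^{h-1}+2(2^{h-3}-2^{h-5}).$$

Call the anchors, the valves, and the integer divider nodes other than $o$ *targets*. The differences

$$\hat1-\hat0=(1,0),\qquad \hat s_j-\hat o=(s_j-o,\mathbf e_j),\qquad \hat y_L'-\hat y_L=(Q+d3^{-L},0)$$

generate $(1,0)$, $(0,\mathbf e_j)$ and $(d3^{-L},0)$ over $\mathbb Z$. So each target $c$ can be written

$$\hat c=\hat o+2\sum_{i=1}^{m}(\hat b_i-\hat b_i'),$$

where each summand is one of these differences or its negative, and $m\geq 1$ is independent of $L$ and $h$.

Put $t_0=0$ and $z_0'=o$. Choose rapidly increasing powers of two $t_1,\dots,t_m$, and introduce auxiliary nodes and instructions

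$$z_i:=z_{i-1}'+2(t_{i-1}-t_i),\qquad z_i':=z_i+2(b_i-b_i'),\qquad c:=z_m'+2(t_m-0). \tag{5}$$

The pair $\{z_i,z_i'\}$ is clean. Its distance from $o-2t_i$ is bounded independently of $t_i$, so adding it is a far placement. Do this for every target. The core is now complete.

**Step 3: the ladder.** By doubling, the ladder is clean with junctions $(0,2^{i-1},2^i)$. After division by $2^h$, it lies in $\mathcal E=\{0,1,\frac12,\frac14,\dots\}$, while the core converges to $\frac{11}{16}$ as $h\to\infty$. For distinct $u,v\in\mathcal E$,

$$u\notin(\tfrac12,1),\qquad \tfrac{u+v}2\notin(\tfrac58,\tfrac34),\qquad 2v-u\notin(\tfrac12,\tfrac34).$$

Each of these intervals contains $\frac{11}{16}$. So for a large fixed $h$, the union of core and ladder is clean, with extreme points $0$ and $2^h$.

**Step 4: links.** Order the non-source nodes as follows: the ladder, $o$, the other integer divider nodes, the two divider blocks, the anchors, the valves. Put the auxiliary nodes of each target just before it, in the order $z_1,z_1',z_2,\dots$. The inputs of every instruction are then sources or earlier nodes.

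Apply the linking operation to the instructions in this order. Insert the new nodes just before the node that the instruction defines. Read all ladder, doubling and linking junctions as (parent, gate, child), and define the vectors $\ell$ of the new nodes by the identity in (C1). The identity for the last junction in (4) is exactly the instruction.

After a link, the extreme points are $q'$ and $\max(q,q'')$. Both precede all nodes of later links. This proves (C3). No source other than $0$ is ever a parent, each divider node reaches an integer node in at most two parent steps, and the number of instructions is bounded. This gives (C1) and the stated bounds.

A valve is never an input or an extreme point. Its parent is the node $q''$ in the link for the last instruction in (5). In that instruction $a<c$, so $q''<q$. Thus $q''$ is never an extreme point and is not used again. This proves (C2). ∎

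## 4. Averaging

Assign a cluster to each $a\in S$, and consider

$$\dot\theta_a=a+\varepsilon^2\nu_a+\varepsilon\sum_{b\in S}\tilde m_b\sin(\theta_b-\theta_a). \tag{6}$$

**Lemma 8.** *Suppose that $\varepsilon\ge3^{-L}$ is exponentially small in $L$, that $0<m_a\le1$ and $|\tilde m_a-m_a|\le\varepsilon^2$, and that $\nu=\nu(\tau)=O^*(1)$. There is a diffeomorphism $\vartheta=\theta+O^*(\varepsilon)$, commuting with common rotations, that transforms (6) into $\dot\vartheta_a=a+\varepsilon^2\Phi_a$, where*

$$\Phi_a=\nu_a+\beta_a+\sum_{(a,b,c)}\frac{m_bm_c}{2(a-b)}\cos(\vartheta_a-2\vartheta_b+\vartheta_c)+O^*(\varepsilon). \tag{7}$$

*The sum runs over the junctions having $a$ as an end. The constants $\beta_a=O^*(1)$ do not depend on $\nu$.*

*Proof.* Let $\partial=\sum_a a\,\partial/\partial\theta_a$, and put

$$f_a=\sum_bm_b\sin(\theta_b-\theta_a),\qquad U_a=\sum_{b\ne a}\frac{m_b\cos(\theta_b-\theta_a)}{b-a}.$$

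Then $\partial U=-f$. The product formula for sines gives

$$
\begin{aligned}
(DU\,f)_a&=\sum_{b\ne a}\frac{m_b}{a-b}\sin(\theta_b-\theta_a)(f_b-f_a)\\
&=\sum_{b\ne a}\sum_c\frac{m_bm_c}{2(a-b)}\Big[\cos(\theta_a-2\theta_b+\theta_c)+\cos(\theta_b-2\theta_a+\theta_c)\\
&\hspace{10em}-\cos(\theta_c-\theta_a)-\cos(\theta_b-\theta_c)\Big].
\end{aligned}
$$

The constant terms sum to $\beta_a$. Junctions with end $a$ give the sum in (7). A junction $(b,a,c)$ with middle $a$ occurs twice, with total coefficient

$$\frac{m_bm_c}2\Big(\frac1{a-b}+\frac1{a-c}\Big)=\frac{m_bm_c\,(2a-b-c)}{2(a-b)(a-c)} .$$

This vanishes for the junctions in (C1). It is $O^*(3^{-L})=O^*(\varepsilon)$ for those in (C2).

Because $S$ is clean, every other term is a multiple of $\cos\psi$, where $\psi$ is a linear form with $|\partial\psi|\ge\eta/2$. Replacing $\cos\psi$ by $-\sin\psi/\partial\psi$ in these terms defines $V=O^*(1)$ such that $\partial V$ cancels them.

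Put $\vartheta=\theta+\varepsilon U+\varepsilon^2V$. This map and its inverse are $O^*(\varepsilon)$-close to the identity, and

$$\dot\vartheta_a=a+\varepsilon^2(\nu+DU\,f+\partial V)_a+O^*(\varepsilon^3).$$

Replacing $\theta$ by $\vartheta$ on the right costs another $O^*(\varepsilon^3)$. ∎

## 5. The reduced equations

### 5.1 Scales and masses

Let $n_*$ be a fixed bound on the depths. Put

$$\lambda=\mu^{4n_*+1},\qquad \rho=\lambda\mu^2,\qquad \delta=\lambda^2\mu^3,\qquad \varepsilon=\delta^2,$$

and define $\mu>0$ by

$$\varepsilon^2\delta=D3^{-L}. \tag{8}$$

Then $\mu$ is exponentially small in $L$, so $O^*(\mu)\to0$. Note that

$$\lambda\rho=\delta/\mu,\qquad \rho^2=\mu\delta,\qquad 3^{-L}\le\varepsilon\le\mu\delta. \tag{9}$$

Choose the masses as follows.

- Put $m_0=1$ and $m_1=m_{s_j}=\mu^{2n_*}$.
- For a locked node $c$ that is neither a valve nor the parent of a valve, put $m_c=\mu^{2\operatorname{depth}c}$.
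- For a valve $w=w_\kappa$, define $m_{\operatorname{par}w}$ and $m_w$ by

$$\frac{m_{\operatorname{par}w}\,m_{\operatorname{gate}w}}{\operatorname{par}w-w}=\lambda,\qquad \frac{m_w\,m_{a_\kappa}}{2(s_{j(\kappa)}-w)}=\delta A_\kappa. \tag{10}$$

The masses in the first two items lie in $[\mu^{2n_*},1]$. By (C2), they include the masses of all gates and anchors. Hence
$$\eta\lambda\le m_{\operatorname{par}w}=O(\mu^{2n_*+1}),\qquad 2\eta\delta A_\kappa\le m_w=O(\delta\mu^{-2n_*}).$$
It follows that all masses are at most 1, and

$$m_c/m_{\operatorname{par}c}=O^*(\mu^2),\qquad m_{s_j}\le m_{a_\kappa},\qquad 1/m_a=O^*(1/\delta). \tag{11}$$

### 5.2 Frequencies

For a locked node $c$, put

$$\chi_c=\vartheta_{\operatorname{par}c}-2\vartheta_{\operatorname{gate}c}+\vartheta_c,\qquad J_c=\frac{m_{\operatorname{par}c}\,m_{\operatorname{gate}c}}{c-\operatorname{par}c}=O^*(1).$$

By (7), its junction contributes $J_c\cos\chi_c$ to $\Phi_c$. It contributes $-(m_c/m_{\operatorname{par}c})J_c\cos\chi_c$ to $\Phi_{\operatorname{par}c}$.

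Define gains $\gamma_c\in[\frac13,23]$ by setting $\gamma_c=23$ for the nodes $p_i$ of both dividers, $\gamma_{w_\kappa}=\sin(\alpha_\kappa(\tau)/2)$ for valves, and $\gamma_c=1$ otherwise. We choose operating points $\chi_c^*$ with

$$J_c\sin\chi_c^*=\lambda\gamma_c. \tag{12}$$

For a valve, $J_c=-\lambda$ by (10), and we take $\chi^*_{w_\kappa}=-\alpha_\kappa(\tau)/2$. For every other locked node, $|J_c|\ge\mu^{4n_*}/\operatorname{diam}S$, and we take $\chi_c^*=\arcsin(\lambda\gamma_c/J_c)=O(\mu)$.

Finally, choose $\nu_a(\tau)=O^*(1)$ to cancel, in (7), the constant $\beta_a$ and the values at $\chi=\chi^*$ of all terms from the junctions in (C1).

### 5.3 Linear stability

Let $u$ be a vector indexed by the locked nodes, extended by zero on the sources. Define

$$(Bu)_c=u_{\operatorname{par}c}-2u_{\operatorname{gate}c}+u_c,\qquad H(\tau)=B\operatorname{diag}(\gamma_c).$$

The matrix $H$ and its $\tau$-derivatives have bounded operator norms.

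**Lemma 9.** *There is $C_0\ge 1$, independent of $L$ and $\tau$, such that $\|e^{-tH}\|\le C_0e^{-t/4}$ for $t\ge0$. In particular, $B$ has a bounded inverse.*

*Proof.* By (C3), $H$ is block triangular with a bounded number of diagonal blocks. A single-node block is a number $\gamma_c\ge\frac13$. For a divider block, the equation $\dot v=-Hv$ reads

$$\dot v_{p_i}=-23v_{p_i}+2v_{y_i},\qquad \dot v_{y_i}=-v_{y_i}+2v_{y_{i-1}}-23v_{p_i},\qquad v_{y_0}=0 .$$

In the variables $\xi_i=v_{y_i}$ and $\zeta_i=46v_{p_i}-4v_{y_i}$, it becomes

$$\dot\xi_i=-3\xi_i+2\xi_{i-1}-\tfrac12\zeta_i,\qquad \dot\zeta_i=-21\zeta_i+12\xi_i-8\xi_{i-1}.$$

Every row is diagonally dominant with margin at least $\frac12$. So the supremum norm of $(\xi,\zeta)$ decays at least like $e^{-t/2}$.

Variation of constants, applied block by block, gives $\|e^{-tH}\|\le C(1+t)^Ce^{-t/3}$. Finally, $B^{-1}=\operatorname{diag}(\gamma_c)\int_0^\infty e^{-tH}dt$. ∎

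### 5.4 Coordinates

For $\varphi\in\mathbb R/2\pi3^L\mathbb Z$, $x\in\mathbb T^n$ and $|v|\le1$, set

$$\vartheta_c-\vartheta_0=c\varphi+\ell_c\cdot x+u_c,\qquad u=B^{-1}(\chi^*+\rho v). \tag{13}$$

This is well defined because $S\subset3^{-L}\mathbb Z$. By (C1), it gives $\chi=\chi^*+\rho v$.

The parametrization is injective. The junction phases $\chi$ determine $v$, and hence $u$. The node 1 determines $\varphi$ modulo $2\pi$. The node $y_L$ has $\ell=0$ and exact denominator $3^L$, so it then determines $\varphi$ modulo $2\pi3^L$. The nodes $s_j$ determine $x$. The dimensions agree, so (13) gives coordinates on a tube in $\mathbb T^S/\mathbb T$.

Define the slow clock
$$\sigma=D3^{-L}\varphi\in\mathbb R/2\pi D\mathbb Z .$$

Let $u^0$ have entries $-\alpha_\kappa/2$ at the valves and zero elsewhere. Valves are neither parents nor gates, so $Bu^0=u^0$. Since $\chi^*+\rho v=u^0+O(\mu)$, Lemma 9 gives $u=u^0+O(\mu)$. By (C2), the phase of an output junction is therefore

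$$\vartheta_{s_j}-2\vartheta_{w_\kappa}+\vartheta_{a_\kappa}=x_j+4k_\kappa\cdot x+l_\kappa\sigma+\alpha_\kappa+O(\mu),\qquad j=j(\kappa). \tag{14}$$

We now list all terms in (7) that remain after the cancellation by $\nu$. The estimates include derivatives in $(x,\tau,v)$ and are uniform in $\sigma$. No derivatives in $\sigma$ are needed.

- By (12), the junction of a locked node $c$ contributes $-\lambda\rho\gamma_cv_c+O^*(\rho^2)$ to $\Phi_c$.
- By (9) and (11), it contributes $O^*(\mu^2\lambda\rho)=O^*(\mu\delta)$ to $\Phi_{\operatorname{par}c}$.
- By (10) and (14), the output junctions contribute $\delta X_j+O(\mu\delta)$ to $\Phi_{s_j}$.
- By (10) and (11), they contribute $O^*(\delta)$ at the anchors.
- The remainder is $O^*(\varepsilon)=O^*(\mu\delta)$.

Thus

$$\Phi_0,\Phi_1=O^*(\mu\delta),\qquad \Phi_{s_j}=\delta X_j+O^*(\mu\delta),\qquad \Phi_c=-\lambda\rho\gamma_cv_c+O^*(\delta)\quad(c\text{ locked}).$$

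Differentiating (13) gives the exact equations

$$
\begin{aligned}
\dot\varphi&=1+\varepsilon^2(\Phi_1-\Phi_0),\\
\dot x_j&=\varepsilon^2\big(\Phi_{s_j}-\Phi_0-s_j(\Phi_1-\Phi_0)\big),\\
\rho\dot v_c&=\varepsilon^2\big(\Phi_{\operatorname{par}c}-2\Phi_{\operatorname{gate}c}+\Phi_c\big).
\end{aligned}
$$

By (8), $\dot\sigma=\varepsilon^2\delta\,(1+O^*(\mu))$. Taking $\sigma$ as the independent variable and using $\delta=\mu\lambda\rho$, we obtain

$$\frac{dx}{d\sigma}=X(x,\tau,\sigma)+R_1,\qquad \frac{dv}{d\sigma}=\Lambda\big(-H(\tau)v+R_2\big), \tag{15}$$

where $\Lambda=\lambda/\delta\to\infty$ and $R_1,R_2=O^*(\mu)\to0$.

## 6. Proof of Theorem 4

The dimension of $v$ grows with $L$, so we construct the invariant manifold directly. Derivatives are measured in multilinear operator norms, for which the chain rule estimates do not depend on the dimension.

### 6.1 The return map

Treat $\tau$ as a variable with $d\tau/d\sigma=0$. Write $y=(x,\tau)$ and $G(y)=(G_\tau x,\tau)$. Let $|v(0)|\le\rho_0:=1/(2C_0)$. Variation of constants gives

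$$v(\sigma)=e^{-\Lambda\sigma H}v(0)+\int_0^\sigma\Lambda e^{-\Lambda(\sigma-s)H}R_2\,ds. \tag{16}$$

Hence $|v(\sigma)|\le\frac12e^{-\Lambda\sigma/4}+o(1)$, and the solution stays in the tube. Because the tube is embedded, the solution map $P=(P_1,P_2)$ of (15) over $[0,2\pi D]$ is the first-return map to $\{\sigma=0\}$. The return time is $2\pi3^L(1+o(1))$.

We claim that

$$P(y,v)=(G(y),0)+o(1)\quad\text{in }C^{r+1}\text{ on }\{|v|\le\rho_0\}. \tag{17}$$

By Lemma 9 and Duhamel's formula, the $\tau$-derivatives of $e^{-tH}$ up to order $r+1$ are at most $Ce^{-t/5}$. So the kernel in (16) and its $\tau$-derivatives have bounded integrals.

Let $Z_j$ be the supremum, over initial data and $0\le\sigma\le2\pi D$, of the norm of the $j$-th derivative of $(y(\sigma),v(\sigma))$ with respect to the initial data. Suppose that $Z_1,\dots,Z_{j-1}$ are bounded. Differentiating (16) bounds the $j$-th derivative of $v$ by $C+o(1)Z_j$. Gronwall's inequality gives the same bound for $y$. Thus $Z_j\le C+o(1)Z_j$, and by induction $Z_1,\dots,Z_{r+1}$ are bounded.

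It follows that $R_1$ and $R_2$, evaluated along solutions, tend to zero in $C^{r+1}$ as functions of the initial data. Gronwall's inequality and (16) now give (17). They also show that $x(\sigma)$ is uniformly close to the solution of $dx/d\sigma=X$ during the whole return.

### 6.2 The invariant graph

Let $\mathcal B$ be the set of maps $v=\psi(y)$ with $\|\psi\|_{C^{r+1}}\le\rho_0$. By (17), the map $G_\psi=P_1(\cdot,\psi(\cdot))$ tends to $G$ in $C^{r+1}$, uniformly on $\mathcal B$. It is therefore a diffeomorphism whose inverse is bounded in $C^{r+1}$. The graph transform

$$\mathcal G\psi=P_2(\cdot,\psi(\cdot))\circ G_\psi^{-1}$$

has $C^{r+1}$ norm $o(1)$, so $\mathcal G$ maps $\mathcal B$ into itself. Moreover,

$$\big|P_2(y,v)-\mathcal G\psi(P_1(y,v))\big|\le o(1)\,|v-\psi(y)|, \tag{18}$$

because the left side vanishes at $v=\psi(y)$ and $\partial_vP=o(1)$.

Taking $v=\psi'(y)$ in (18), for another $\psi'\in\mathcal B$, shows that $\mathcal G$ is a contraction in the uniform norm. Its iterates converge uniformly, and by Arzelà–Ascoli in $C^r$, to an invariant graph. The induced map on this graph tends to $G$ in $C^r$ as $L\to\infty$. By (18), its normal contraction factor tends to zero.

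### 6.3 From clusters to oscillators

Put $K_0=\varepsilon\sum_am_a$ and $\pi_a=m_a/\sum_bm_b$. For fixed $L$ and large $N$, choose positive integers $N_a$ with sum $N$ and $N_a/N\to\pi_a$. Define $\tilde m_a$ by $\varepsilon\tilde m_a=K_0N_a/N$. Then $|\tilde m_a-m_a|\le\varepsilon^2$ for all large $N$.

Give $N_a$ oscillators the frequency $a+\varepsilon^2\nu_a(\tau)$. With coupling $K_0$, system (1) restricted to the cluster synchronization manifold is exactly (6). Multiplying all frequencies by $K/K_0$ gives coupling $K$ and only rescales time.

It remains to check stability within the clusters. This is the frequency-separation mechanism of [14, 11]. Along any orbit in the cluster manifold, a perturbation $\xi$ supported in cluster $a$ and having zero sum satisfies the linearized equation

$$\dot\xi=-\varepsilon\,Y_a\,\xi,\qquad Y_a=\tilde m_a+\sum_{b\ne a}\tilde m_b\cos(\theta_b-\theta_a).$$

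Such perturbations span the normal space of the cluster manifold. The function
$$\sum_{b\ne a}\frac{\tilde m_b\sin(\theta_b-\theta_a)}{b-a}$$
is $O^*(1)$, and its time derivative is $Y_a-m_a+O^*(\varepsilon)$. By (11), $\varepsilon/m_a=O^*(\delta)$. So for large $L$,

$$\int_0^tY_a\,dt'\ge\tfrac12m_at-O^*(1)\qquad(t\ge0). \tag{19}$$

This bound is uniform over the cluster manifold, which is therefore locally exponentially stable. One return takes time of order $(\varepsilon^2\delta)^{-1}$. By (11) and (19), the factor $\exp(-\varepsilon\int Y_a)$ over one return tends to zero as $L\to\infty$.

Extend the section $\{\sigma=0\}$ off the cluster manifold by evaluating $\sigma$ on the cluster means. The graph from §6.2 is then $r$-normally attracting for the full return map, with arbitrarily strong normal contraction. Fix $L$ large, and then take any sufficiently large $N$. The persistence theorem supplies an open set of frequencies. This proves Theorem 4. ∎

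## 7. Proofs of the main results

### Proof of Theorem 1

We treat a family $F_\tau$. Form the closed manifold

$$W=(M\times\mathcal T\times\mathbb R)\big/\big((z,\tau,\sigma+2\pi D)\sim(F_\tau z,\tau,\sigma)\big).$$

The flow of $\partial_\sigma$ for time $2\pi D$ induces $F_\tau$ on $\{\sigma=0\}$.

Choose a smooth map $\iota:W\to\mathbb T^n$ such that $4\iota$ is an embedding. A Whitney embedding into a small cube will do. Identify $W$ with its image in $\mathbb T^n\times\mathcal T\times\mathbb T$ under $(\iota,\tau,\sigma\bmod2\pi)$. Each slice with $\tau$ and $\sigma$ fixed is a closed submanifold of $\mathbb T^n$, consisting of $D$ copies of $M$. The field $\partial_\sigma$ takes the form $(X^0,0,1)$.

Near $W$, let $\Pi x$ be the nearest point to $x$ in the corresponding slice, and put

$$X^1(x,\tau,\sigma)=X^0(\Pi x,\tau,\sigma)-\Gamma\,(x-\Pi x).$$

The dynamics on $W$ does not depend on $\Gamma$. Normal vectors contract at rate at least $\Gamma-C$, with $C$ independent of $\Gamma$. So for large $\Gamma$, the time-$2\pi D$ map has an $r$-normally attracting copy of $M\times\mathcal T$ on which it equals $(F_\tau,\tau)$.

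The covering map $(x,\tau,\sigma)\mapsto(4x,\tau,\sigma)$ is injective on $W$, and hence on a neighbourhood of $W$. There are therefore smooth complex functions $h_j$ on $\mathbb T^n\times\mathcal T\times\mathbb T$ with

$$X_j^1=\operatorname{Re}\big(e^{ix_j}h_j(4x,\tau,\sigma)\big)\quad\text{near }W.$$

Use this formula to define $X^1$ everywhere. Truncating the Fourier series of $h_j$ in $(x,\sigma)$ approximates $X_j^1$ in $C^{r+1}$ by a finite sum of terms

$$\operatorname{Re}\big(c(\tau)\,e^{i(x_j+4k\cdot x+l\sigma)}\big).$$

The map $(\alpha_1,\alpha_2,\alpha_3)\mapsto e^{i\alpha_1}+e^{i\alpha_2}+e^{i\alpha_3}$ vanishes at $(\pi/3,\pi,5\pi/3)$ and is a submersion there. For large $A$ we can thus write $c(\tau)=A\sum_{m=1}^3e^{i\alpha_m(\tau)}$, with smooth $\alpha_m$ taking values in $[\pi/4,7\pi/4]$. The truncated field is therefore admissible.

By Theorem 4, system (1) carries a family of maps of $\mathbb T^n$ that is as $C^r$-close as we wish to the time-$2\pi D$ map of $X^1$. Apply the persistence theorem on $\mathbb T^n\times\mathcal T$. It gives a normally attracting manifold $C^r$-close to $M\times\mathcal T$. Nearest-point projection in $x$ parametrizes this manifold while preserving $\tau$. The induced family $\tilde F_\tau$ is $C^r$-close to $F_\tau$.

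The contraction normal to $\mathbb T^n$ is arbitrarily strong, so each resulting copy of $M$ is also $r$-normally attracting for the full return map. A last application of persistence gives the open set of frequencies. The remaining assertions are inherited from Theorem 4. ∎

### Proof of Proposition 2

We may assume $\sum\omega_i=0$. The vector field of (1) is

$$f=\omega+\nabla V,\qquad V=\frac K{2N}\sum_{i,j}\cos(\theta_i-\theta_j).$$

Its components sum to zero, so the phase-locked states are exactly its zeros. On the given manifold we therefore have $|f|\ge c>0$ in the Euclidean norm.

Choose an integer $q\geq1$ and $\omega'\in q^{-1}\mathbb Z^N$ with zero sum and $|\omega'-\omega|<c$. The function $\Psi=q(\omega'\cdot\theta+V)\bmod2\pi$ is well defined on $\mathbb T^N/\mathbb T$, and

$$\dot\Psi=q\,(f+\omega'-\omega)\cdot f>0$$

on the manifold. By compactness, $\Psi^{-1}(0)$ is a global cross-section. ∎

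### Proof of Corollary 3

We use standard facts about hyperbolic toral automorphisms [12].

**(a)** Choose $\mathcal U$ to consist of maps conjugate to $F$. For the second claim, let $F$ be a hyperbolic automorphism of $\mathbb T^2$. For small $\mathcal U$, all its members are transitive Anosov maps with a common lower bound on their expansion. The corresponding invariant three-manifold is normally attracting, so it is a uniformly hyperbolic attractor. The return times are bounded independently of $N$, which gives the bound on the exponent.

**(b)** We use the theorem of Newhouse and Robinson [16, 21]. Suppose that a sufficiently smooth one-parameter family of surface diffeomorphisms generically unfolds a quadratic homoclinic tangency of an area-contracting saddle. Then some members of the family have infinitely many hyperbolic sinks. The hypothesis is open among $C^r$ families for large $r$.

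Apply Theorem 1(2) to such a family, parametrized by a circle. Every sink of $\tilde F_\tau$ gives an asymptotically stable periodic orbit of (1) modulo rotation.

**(c)** Take $M=\mathbb T\times\mathbb T^2$ and

$$F(\xi,z)=(\xi+\cos z_1,\ Az),\qquad A=\begin{pmatrix}5&2\\2&1\end{pmatrix}.$$

In the proof of Theorem 1, add to $\iota$ a first coordinate $\xi+\beta(\sigma)\cos z_1$. Here $\beta$ is smooth, equals 0 near $\sigma=0$, and equals 1 near $\sigma=2\pi D$. During the return starting at $\jmath(\xi,z)$, the lift of $x_1$ then increases by $\cos z_1$, up to an arbitrarily small error. This remains true for nearby $\omega$.

By shadowing, there is a continuous map $\Xi:M\to\mathbb T^2$, uniformly close to $(\xi,z)\mapsto z$, with $\Xi\circ\tilde F=A\circ\Xi$. It is onto, because its restriction to $\{0\}\times\mathbb T^2$ has degree one.

The map $A$ fixes $(0,0)$ and $(\pi,0)$. Some orbit of $A$ stays alternately near these two points for rapidly increasing times, so that its averages of $\cos z_1$ have upper limit $1$ and lower limit $-1$. Along a Kuramoto solution lying over this orbit, $x_1(t)/t$ has a positive upper limit and a negative lower limit. By (13),

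$$x_1=\theta_{s_1}-\theta_0-s_1(\theta_1-\theta_0)+O(1),$$

where each $\theta_a$ is the phase of any oscillator in cluster $a$. At least one of these three phases has no mean frequency.

**(d)** Take $\Omega_a$ and $\pi_a$ from Theorem 1. Consider the mixture of Lorentzian densities with centres $\Omega_a$, weights $\pi_a$ and common half-width $\Delta$. Its Ott–Antonsen equations are

$$\dot z_a=(i\Omega_a-\Delta)z_a+\frac K2\big(Z-\bar Zz_a^2\big),\qquad Z=\sum_b\pi_bz_b,$$

again taken modulo common rotation. The quantities $\xi_a=1-|z_a|^2$ satisfy

$$\dot\xi_a=-K\operatorname{Re}(Z\bar z_a)\,\xi_a+2\Delta|z_a|^2. \tag{20}$$

For $\Delta=0$, the torus $\{|z_a|=1\}$ is invariant. Up to the time rescaling in §6.3, the flow on it is (6) with $\tilde m=m$, and its normal linearization is the one estimated in (19). So this flow carries some $\tilde F\in\mathcal U$. By persistence, the same holds for small $\Delta>0$.

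On the perturbed manifold, (20) shows that one return sends $\xi_a$ to $k\xi_a+b$, where $0<k<1$ and $b>0$ depend on the point. The return map is onto this manifold, so the minimum of $\xi_a$ on it must be positive. Equation (20) preserves positivity between returns. The attracting manifold therefore lies in the open unit polydisc. ∎
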